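\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newcommand{\XX}{\mathfrak X}
\newcommand{\gl}{\mathfrak g}
\newcommand{\TT}{\mathbb T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\no}{\noindent}

\begin{document}

\title{\bf Structurally stable recurrence for flows on non-orientable 2-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every closed non-orientable surface of genus at least $4$ there is a vector
field $X$ with nontrivial recurrent trajectories, no closed trajectory and no
saddle connection, which has the following property: if $Z$ is $C^2$-small and
vanishes at the saddles, then $X+Z$ is topologically equivalent to $X$.

The field $X$ is $C^\infty$ except at finitely many saddles, where it is an
arbitrarily small Lipschitz perturbation of a linear saddle. Thus, for
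$2\le r\le\infty$, the density of Morse--Smale fields, Peixoto's
characterization of structural stability and the $C^r$-closing lemma all fail
once such saddles are admitted. They also fail for $C^\infty$ flows on the
punctured surface.
\end{abstract}

\section{Introduction}

Peixoto [Pei] proved that, on a closed orientable surface, the structurally stable
$C^r$ vector fields are the Morse--Smale ones, and that they are dense. The main
step is to destroy nontrivial recurrence by pushing all trajectories to the same
side. On a non-orientable surface the successive pushes received by a trajectory
have both signs, and they might cancel. For $r\ge2$ it has not been known whether
this is merely a defect of the proof, or whether nontrivial recurrence can be
structurally stable. The question is one of the main reasons for seeking a
$C^r$-closing lemma on surfaces; see the survey [A-Z].

For $r=1$ the difficulty is removed by Pugh's closing lemma [Pug]. For all $r$,
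Peixoto's theorem holds in non-orientable genus at most $3$ [Mar, Gu1];
non-orientable recurrence first occurs in genus $4$ [Gu2]. On orientable surfaces
Gutierrez [Gu4] obtained $C^r$-closing, by the twists $X+tX^\perp$, for almost every
combinatorial type; see also Lloyd [Llo]. Gutierrez and Pires [G-P] obtained it on
all surfaces under a contraction hypothesis. Nogueira [Nog] showed that almost every
interval exchange with flips has periodic points. In the negative direction, Carroll
[Car] showed that twists do not always close, and Gutierrez [Gu3] found a flow on the
punctured torus having a Whitney $C^2$ neighborhood without closed trajectories.
The latter is the result closest to ours. Its surface is orientable, so a twist
still alters the recurrent dynamics.

We show that the cancellation does occur, and for all small perturbations at once.
As in [Gu3], we use the freedom available near singular points. There we prescribe
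the holonomy, periodically in the logarithm of the scale, so that the return map
becomes an \emph{attracting} fixed point of a renormalization. The reduction of
a renormalization to M\"obius maps is familiar from circle maps with breaks [K-V].

We do not settle the problem for vector fields which are $C^r$ at their saddles,
$r\ge 2$. Our examples do show that it cannot be solved by a perturbation argument,
supported away from the singularities, which uses only their $C^1$ hyperbolicity.

\section{Statement of the results}

Let $\TT$ be the circle. An \emph{arc exchange} is a homeomorphism
$T:\bigcup D_b\to\bigcup R_b$ with $T(D_b)=R_b$, where $\{D_b\}$ and $\{R_b\}$
are finite families of pairwise disjoint closed arcs of $\TT$. It may reverse the
orientation of some arcs. Conjugacies between arc exchanges are homeomorphisms of
the whole circle.

\begin{teo}\label{circle}
There is an arc exchange $T$, which is a $C^\infty$ diffeomorphism in the interior
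of its domain, has a minimal Cantor set and has no periodic point, such that
$g\circ T$ is conjugate to $T$ for every diffeomorphism $g$ of $\TT$ sufficiently
$C^2$-close to the identity.
\end{teo}

From now on $M$ is a closed non-orientable surface of genus at least $4$, with a
riemannian metric. Given a finite set $\Gamma\subset M$, let $\XX^r_\Gamma(M)$ be
the space of vector fields $Z$ which vanish on $\Gamma$, are $C^r$ on
$M\setminus\Gamma$, and have finite norm
$$
\|Z\|_{\Gamma,r}=\max_{0\le j\le r}\ \sup_{z\notin\Gamma}\
\mathrm{dist}(z,\Gamma)^{\,j-1}\,|D^jZ(z)| .
$$
For $r=\infty$ we use all these norms. Such fields are Lipschitz, so they generate
flows. Every $C^r$ field $Z$ on $M$ which vanishes on $\Gamma$ satisfies
$\|Z\|_{\Gamma,r}\le \mathrm{const}\,\|Z\|_{C^r}$. Recall that, for a $C^\infty$
field with hyperbolic singularities, every small perturbation can be made to vanish
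at the singularities by a small change of coordinates.

\begin{teo}\label{main}
Given $\gamma>0$, there are a finite set $\Gamma\subset M$, a field
$X\in\XX^\infty_\Gamma(M)$ and $\varepsilon>0$ such that:
\begin{enumerate}
\item[(a1)] Near each point of $\Gamma$, in smooth coordinates, $X$ differs from
$x\partial_x-y\partial_y$ by a field with Lipschitz constant less than $\gamma$.
The other singularities are hyperbolic and finite in number.
\item[(a2)] $X$ has nontrivial recurrent trajectories. It has no closed trajectory
and no saddle connection.
\item[(a3)] Every $Y$ with $\|Y-X\|_{\Gamma,2}<\varepsilon$ is topologically
equivalent to $X$.
\end{enumerate}
\end{teo}

So, for $2\le r\le\infty$, the space $\XX^r_\Gamma(M)$ contains an open set of
structurally stable fields with nontrivial recurrence and without closed
trajectories. The perturbations in (a3) include the rotations of $X$ by any
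$C^2$-small variable angle on $M$.

The next result concerns the Whitney topology, which is the usual one on open
surfaces [Gu3, KKN]. Say that a field is \emph{stable off $\Gamma$} if its
restriction to $M\setminus\Gamma$ is topologically equivalent to every field in
some Whitney $C^2$ neighborhood.

\begin{teo}\label{variants}
There are two vector fields on $M$, both $C^\infty$ on $M\setminus\Gamma$, stable
off $\Gamma$ and satisfying (a2), such that the first is $C^\infty$ on $M$ with
finitely many singularities, and the second is $C^1$ on $M$ with only hyperbolic
singularities.
\end{teo}

\section{Proof of the results}

\no{\bf The combinatorial model.}
The closed non-orientable surface $M_0$ of genus $4$ carries a pseudo-Anosov map
$\varphi$ with an orientable invariant foliation [A-Y, L-S]. Orient this foliation
and call it vertical. Replacing $\varphi$ by a positive or negative power, we assume
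that it contracts the horizontal leaves and fixes every separatrix. We use the
following standard facts [FLP]. There is no closed leaf, and no leaf joins two
singular points. Any given transversal arc is crossed by every sufficiently long
vertical segment. The last statement also holds in the orientation cover of $M_0$,
which is connected and to which $\varphi$ lifts.

Take a circle $S_0$ transversal to the vertical foliation, with return map $E_0$.
Cut $M_0$ along $S_0$, and along each vertical separatrix from its singular point up
to $S_0$. We get finitely many rectangles, each with exactly one singular point on
each lateral side. The corresponding sectors, between consecutive vertical
separatrices, will be called \emph{corners}.

In each corner $c$ take a short initial segment $H_c$ of the horizontal separatrix,
oriented away from the singular point and ending on a vertical separatrix. Let
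$H_c^-,H_c^+\subset S_0$ be its vertical projections to the bottom and to the top of
its rectangle. We take the $H_c$ so short that all the arcs $H_c^\pm$ have disjoint
interiors. Let $\Sigma$ be the disjoint union of the $H_c$. The return map $E$ to
$\Sigma$ is an exchange, with flips, of finitely many intervals $\Delta_j$. These are
the bases of the return rectangles, and their endpoints lie on vertical separatrices.

The return map to $\varphi(\Sigma)\subset\Sigma$ is $\varphi E\varphi^{-1}$. It equals
$E^{q_i}$ on $\varphi(\Delta_i)$, and $\Sigma$ is tiled by the \emph{floors}
$$
\Delta_{i,t}=E^t\varphi(\Delta_i),\qquad 0\le t<q_i .
$$
A floor is positive or negative according as $E^t\varphi$ preserves or reverses
orientation on $\Delta_i$. It is \emph{free} if $0<t<q_i-1$. Here we have replaced
$\varphi$ by a high power, keeping $\Sigma$ fixed, so that $q_i$ is well defined and:
\begin{enumerate}
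\item[(b1)] each floor $\Delta_{i,t}$ lies in a single interval $\Delta_{j(i,t)}$;
\item[(b2)] the free floors in each $\Delta_j$ form three consecutive groups, and
each group contains, for every $i$, at least three positive and three negative floors
$\Delta_{i,t}$.
\end{enumerate}
Indeed, the sides of the return rectangles over $\varphi(\Sigma)$ contain arbitrarily
long initial segments of all the vertical separatrices, hence the endpoints of all the
$\Delta_j$. This gives (b1). These rectangles are also arbitrarily thin and tall. So
their lifts cross, many times, both lifts of three given disjoint subintervals of
$\mathrm{int}\,\Delta_j$. This gives (b2), and it is the only place where
non-orientability is used.

In an interval $\Delta_j$, the floors with $t=0$, if any, occupy the end at the
singular point. Those with $t=q_i-1$, if any, occupy the end which $E$ takes to a
singular point. These two ends are different, as no leaf joins singular points.

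\medskip
\no{\bf A new geometry for the floors.}
For each corner take two copies $I_c^-$ and $I_c^+$ of $[-1,1]$. Represent the
intervals $\Delta_j\subset H_c$, in their order, by disjoint closed intervals
$J_j\subset I_c^+$: the first is $[-1/100,1/2]$ and the others lie in $(1/2,1)$.
Represent the intervals $E(\Delta_j)\subset H_c$ in the same way by
$J_j'\subset I_c^-$. Let $A_j:J_j\to J'_j$ be the affine bijection with the
orientation of $E|\Delta_j$. If both $J_j$ and $J_j'$ contain $0$, then $A_j$ is
decreasing, by the preceding paragraph, and so $A_j(0)=A_j^{-1}(0)=49/100$.

Let $\gl$ be the space of real polynomials of degree at most $2$, regarded as the Lie
algebra of M\"obius vector fields. A real M\"obius map $h$, of either orientation,
acts on $\gl$ by $h^*\xi=(\xi\circ h)/Dh$, and
$h^{-1}\circ\exp\xi\circ h=\exp(h^*\xi)$.

\begin{prop}\label{design}
For every $\sigma>0$ there are $\delta\in(0,1/100)$ and M\"obius maps
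$h_{i,t}:J_i\to\mathrm{int}\,J_j$, where $j=j(i,t)$, such that:
\begin{enumerate}
\item[(c1)] $h_{i,0}(y)=\delta y$ and $A_jh_{i,q_i-1}(y)=\delta A_i(y)$. The other
maps have the form $y\mapsto x+a/(b-y)$ with $b\in\{2,3,4\}$.
\item[(c2)] The intervals $h_{i,t}(J_i)$ are pairwise disjoint, are ordered and
oriented like the floors, and have total length less than $\sigma$. Moreover
$h_{i,t}(J_i)\subset(1/10,1)$ if $t>0$, and $A_jh_{i,t}(J_i)\subset(1/10,1)$ if
$t<q_i-1$.
\item[(c3)] For all $i$ and $j$,
$$\sum_{t\,:\,j(i,t)=j}h_{i,t}^*=0\quad\mbox{in }\mathrm{End}(\gl).$$
\end{enumerate}
\end{prop}

\no{\bf Proof:}
Take $\delta$ small and define the maps of the non-free floors by (c1). Their images
have length $O(\delta)$, lie near $0$ or near $A_j^{-1}(0)$, and are correctly ordered
and oriented.

Fix three points $z_1<z_2<z_3$ in the middle third of $J_j$. To the free floors in
$\Delta_j$ assign distinct points $x$, in the same order, putting those of the $l$-th
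group very near $z_l$. Assign also numbers $b\in\{2,3,4\}$ so that all three values
occur for each group, each $i$ and each sign. This is possible by (b2). To a free
floor of sign $s=\pm1$ we associate the map
$$
h(y)=x+\frac{s}{w(b-y)},
$$
where $w>0$ is to be chosen. We have
$$
h^*\xi=ws\,\xi(x)(b-y)^2+\xi'(x)(b-y)+\frac{s}{2w}\,\xi'' .
$$

Fix $i,j$, and let $t$ run over the free floors $\Delta_{i,t}\subset\Delta_j$. Put
$\Omega_t\xi=s_t\,\xi(x_t)(b_t-y)^2$. The nine operators
$\xi\mapsto\xi(z_l)(b-y)^2$ are a basis of $\mathrm{End}(\gl)$. Each of them, with
each sign, is very close to some $\Omega_t$. Therefore the nonnegative combinations
of the $\Omega_t$ fill $\mathrm{End}(\gl)$. Hence the linear map
$\Omega(w)=\sum w_t\Omega_t$ has a right inverse $\Omega^+$. Writing $-\sum\Omega_t$
as a nonnegative combination, we also find $w^0\in\ker\Omega$ with all entries
positive.

Look for $w=Nw^0+\Omega^+V$, with $N$ large and $V\in\mathrm{End}(\gl)$. Equation
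(c3) takes the form $V=V_0+\sum_tV_t/w_t$, where the operators $V_0,V_t$ do not
depend on $w$. For large $N$ the right-hand side maps the closed unit ball about $V_0$
continuously into itself, so there is a solution. As $N\to\infty$ all $w_t$ tend to
infinity and the images shrink to the points $x_t$. This gives (c2). \qed

\medskip

The floors $\Delta_{i,t}\subset H_c$ with $t\ge1$ are represented in $I_c^-$ by the
intervals $A_{j(i,t-1)}h_{i,t-1}(J_i)$, and in $I_c^+$ by the intervals $h_{i,t}(J_i)$.
Both families lie in $(1/10,1)$ and have the same order and orientations. So there is
an increasing $C^\infty$ diffeomorphism $C_c$ of $[\delta,1]$, equal to the identity
near the endpoints, such that
\begin{equation}\label{C}
C_c\circ A_{j(i,t-1)}\circ h_{i,t-1}=h_{i,t}\quad\mbox{on a neighborhood of }J_i .
\end{equation}
Extend it to $[0,\infty)$ by $C_c(\delta x)=\delta C_c(x)$ and $C_c(0)=0$. This will be
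the holonomy past a saddle.

\medskip
\no{\bf Renormalization.}
Let $P$ be an increasing homeomorphism between intervals $[0,a]$ and $[0,a']$, which is
a $C^2$ diffeomorphism away from $0$. Call $P$ \emph{$\eta$-straight} if
$$|x\,D^2P(x)/DP(x)|\le\eta\quad\mbox{for all }x>0 .$$
This property is invariant under linear changes of coordinates in the source and in
the target. For $\eta\le1/2$, integration gives $|xDP/P-1|\le\eta$. Thus inverses of
$\eta$-straight maps, and compositions of two of them, are $O(\eta)$-straight. If
moreover $P(1)=1$, then $P$ is $O(\eta)$-close to the identity in $C^2([1/10,1])$.

A \emph{system} consists of $C^2$ embeddings $F_j$ of the intervals $J_j$, each into
the interval $I^-_c$ containing $J_j'$, and of increasing homeomorphisms $P_c,Q_c$ of
$[0,1]$. We regard
$$G_c=Q_c\circ C_c\circ P_c$$
as a map from $[0,1]\subset I_c^-$ to $[0,1]\subset I_c^+$. The system is
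\emph{$(\eta,\Lambda)$-close} if:
\begin{enumerate}
\item[(d1)] all $P_c$ and $Q_c$ are $\eta$-straight;
\item[(d2)] $F_j=A_j\circ e_j$ and $e_j=\exp\xi_j+\rho_j$, where $\xi_j\in\gl$,
$|\xi_j|\le\Lambda\eta$ and $\|\rho_j\|_{C^2(J_j)}\le\eta$.
\end{enumerate}

To renormalize, we pass to the intervals $[0,P_c^{-1}(\delta)]$ and $[0,Q_c(\delta)]$.
Put $L_c^-(x)=P_c^{-1}(\delta)\,x$ and $L_c^+(x)=Q_c(\delta)\,x$. Omitting the index
$c$ when it is determined by the domain, define
\begin{gather*}
g_{i,0}=L^+|J_i,\qquad g_{i,t+1}=G\circ F_{j(i,t)}\circ g_{i,t}\quad(0\le t<q_i-1),\\
\widehat F_i=(L^-)^{-1}\circ F_{j(i,q_i-1)}\circ g_{i,q_i-1},\\
\widehat P(x)=\delta^{-1}P(L^-x),\qquad \widehat Q(x)=(L^+)^{-1}Q(\delta x).
\end{gather*}
The system $(\widehat F_i,\widehat P_c,\widehat Q_c)$ is the \emph{renormalization}.
Since $C_c$ commutes with multiplication by $\delta$,
\begin{equation}\label{G}
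\widehat G_c=(L_c^+)^{-1}\circ G_c\circ L_c^- .
\end{equation}
By (c1) and (\ref{C}), the system $(A_j,\id,\id)$ is its own renormalization.

\begin{prop}\label{sink}
Make the above construction with $\sigma$ small enough. Then there is $\Lambda\ge1$
such that, for every sufficiently small $\eta>0$, the renormalization of an
$(\eta,\Lambda)$-close system is defined and $(\eta,\Lambda)$-close. Its maps $g_{i,t}$
tend to $h_{i,t}$ in the $C^1$ topology, uniformly as $\eta\to0$.
\end{prop}

\no{\bf Proof:}
Condition (d1) is inherited because straightness is scale invariant. We prove (d2).
Constants denoted by $k_0$ are independent of $\sigma$, $\Lambda$ and $\eta$. Constants
denoted by $k_1$ may depend on the maps $h_{i,t}$, but not on $\Lambda$ or $\eta$.
The number $\eta$ is chosen last.

By (c1) and (\ref{C}), the map $A_i^{-1}\widehat F_i$ is a composition of the following
factors:
\begin{itemize}
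\item $h^{-1}e_jh$, with $h=h_{i,t}$ and $j=j(i,t)$, once for each $t$;
\item $h^{-1}Ph$ with $h=A_jh_{i,t}$, and $h^{-1}Qh$ with $h=h_{i,t+1}$, for $t<q_i-1$;
\item at the two ends, the affine maps $\delta^{-1}L^+$ and
$A_i^{-1}\circ(\delta(L^-)^{-1})\circ A_i$.
\end{itemize}
The last two factors are within $k_1\eta$ of the identity. By (c2), the maps $P$ and $Q$
are evaluated only in $(1/10,1)$. All the factors are defined on a fixed neighborhood
of $J_i$ and tend to the identity with $\eta$. So the renormalization is defined, and
the last assertion holds.

Consider a factor $h^{-1}fh$, where $f$ is $e_j$, $P$ or $Q$. Put $\mu=\exp\xi_j$ in
the first case and $\mu=\id$ in the others. Then
$\|\mu^{-1}f-\id\|_{C^2}\le k_0\eta$. Let $a$ be the affine map tangent to $\mu^{-1}f$
at a point of $h(J_i)$, and write $f=\mu\circ a\circ v$. Thus $a$ is within $k_0\eta$ of
the identity, $v$ is tangent to the identity at that point, and $|D^2v|\le k_0\eta$.
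By (c1), $h$ is one of the four maps $y$ and $1/(b-y)$, $b=2,3,4$, followed by an affine map whose
slope is comparable to the length $|h(J_i)|$. Therefore
$$
\|h^{-1}vh-\id\|_{C^2}\le k_0\,|h(J_i)|\,\eta .
$$

Delete all the maps $h^{-1}vh$ from the composition. What remains is a M\"obius map
$\widehat\mu_i$, whose partial products are as close to the identity as we wish. By (c2),
$$
\|A_i^{-1}\widehat F_i-\widehat\mu_i\|_{C^2(J_i)}\le k_0\sigma\eta\le\eta ,
$$
provided $\sigma$ was chosen small enough. Finally $\widehat\mu_i=\exp\widehat\xi_i$, where
$$
\Big|\widehat\xi_i-\sum_t h_{i,t}^*\,\xi_{j(i,t)}\Big|\le k_1\eta+k_1\Lambda^2\eta^2 .
$$
The sum vanishes by (c3). It is enough to take $\Lambda\ge 2k_1$ and then $\eta$ small. \qed

\medskip

Fix such $\sigma,\Lambda,\eta$, so that the $g_{i,t}$ are also contractions by a factor at most
$1/2$, with disjoint images in $\bigcup J_j$, and the images of the $F_j$ are disjoint.

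Let $K$ be the Cantor set obtained from $\Sigma$ by doubling the interior points that
lie on vertical separatrices. The maps $E$ and $\varphi$ act on $K$, and the floors give
a partition of $K$ into open and closed sets. Denote by $K_c$ the part of $K$ over
$H_c$, and by $o_c$ its first point.

\begin{prop}\label{cantor}
For every $(\eta,\Lambda)$-close system there are continuous strictly increasing maps
$\theta^\pm:K_c\to[0,1]\subset I_c^\pm$ such that
$$
\theta^\pm(o_c)=0,\qquad G\circ\theta^-=\theta^+,\qquad
F_j\circ\theta^+=\theta^-\circ E\ \mbox{ over }\Delta_j .
$$
\end{prop}

\no{\bf Proof:}
Use the index $n\ge0$ for the objects of the $n$-th renormalization. Each point of $K$
is uniquely of the form $E^t\varphi(k)$, with $k$ over $\Delta_i$ and $0\le t<q_i$.
Iterating this gives an infinite address, which determines the point. As the maps
$g^n_{i,t}$ are uniform contractions, the equations
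$$
\theta_n^+(E^t\varphi k)=g^n_{i,t}\big(\theta^+_{n+1}(k)\big)
$$
define continuous maps $\theta_n^+$. They are strictly increasing, because the images
of the $g^n_{i,t}$ are disjoint, and are ordered and oriented like the floors. Define
$\theta_n^-$ by $\theta^-_n\circ E=F^n_j\circ\theta^+_n$. It is strictly increasing too.

The definitions of $g_{i,0}$ and $\widehat F_i$ give
\begin{equation}\label{scale}
\theta_n^\pm\circ\varphi=L_n^\pm\circ\theta^\pm_{n+1}.
\end{equation}
Since $\varphi(o_c)=o_c$ and the $L_n^\pm$ are uniform linear contractions, we get
$\theta^\pm_n(o_c)=0$. The definition of $g_{i,t+1}$ gives $G_n\circ\theta_n^-=\theta_n^+$
on $K\setminus\varphi(K)$, for every $n$. By (\ref{G}) and (\ref{scale}) this identity
propagates to $\varphi^m(K)\setminus\varphi^{m+1}(K)$, for every $m$. The only
remaining points are the $o_c$, where it is clear. Take $\theta^\pm=\theta^\pm_0$. \qed

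\medskip
\no{\bf The arc exchange.}
The return rectangles over the intervals $\Delta_j$ cut $S_0$ into finitely many arcs.
The rectangle over $\Delta_j$ contributes a chain of arcs, each mapped to the next by
$E_0$. The first arc of the chain is in some $H_c^+$, the last is in some $H^-_{c'}$, and
the intermediate ones are outside the interiors of all the $H^\pm_c$.

On $\TT$ place disjoint closed arcs, in the same cyclic order and with the same
orientations: a copy of $I_c^\pm$ for each $H_c^\pm$, and a copy of $J_j$ for each
intermediate arc of the $j$-th chain. Each continuity arc of $E_0$ has some $H_c^-$ at
each of its ends. Let $D_b$ be the corresponding arc of $\TT$, bounded by the zeros of
these two intervals $I^-_c$. Define $R_b$ in the same way from the $I_c^+$. The $D_b$
are pairwise disjoint, and so are the $R_b$.

Let $T=C_c$ from $[0,1]\subset I_c^-$ to $[0,1]\subset I_c^+$. Let $T$ map each interval of the
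$j$-th chain affinely onto the next, so that the composition along the chain is
$A_j:J_j\to J_j'$. These prescriptions are monotone in each $D_b$. Extend them to
homeomorphisms $T:D_b\to R_b$ which are $C^\infty$ diffeomorphisms in the interiors.

Call an arc exchange $\widetilde T$ an \emph{$\varepsilon$-perturbation} of $T$ if:
\begin{enumerate}
\item[(e1)] the endpoints of its arcs are within $\varepsilon$ of those of $T$, and
$\widetilde T$ is $\varepsilon$-close to $T$ in the $C^2$ topology on a fixed compact
neighborhood, inside $\bigcup\mathrm{int}\,D_b$, of the non-final intervals of the chains;
\item[(e2)] after recentering the coordinates of the $I_c^\pm$ at the new endpoints, and
rescaling them by factors within $\varepsilon$ of $1$, we have
$\widetilde T=Q_c\circ C_c\circ P_c$ on $[0,1]$, where $P_c$ and $Q_c$ are
$\varepsilon$-straight homeomorphisms of $[0,1]$.
\end{enumerate}

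\begin{prop}\label{stable}
The map $T$ has a minimal Cantor set and no periodic point. For $\varepsilon$ small, every
$\varepsilon$-perturbation $\widetilde T$ is conjugate to $T$ by an orientation-preserving
homeomorphism which takes each $D_b$ and $R_b$ to the corresponding arc.
\end{prop}

\no{\bf Proof:}
Let $F_j$ be the composition of $\widetilde T$ along the $j$-th chain, written in the
coordinates of (e2). For $\varepsilon$ small, $(F_j,P_c,Q_c)$ is an $(\eta,\Lambda)$-close system.

Let $K_0$ be the Cantor set obtained from $S_0$ by doubling the points on vertical
separatrices. Then $E_0$ induces a minimal homeomorphism of $K_0$. Spread the map
$\theta^+$ of Proposition \ref{cantor} along the chains by means of $\widetilde T$. On the last
intervals this gives $\theta^-$. We obtain an embedding $\theta:K_0\to\TT$ which preserves the
cyclic order and satisfies $\widetilde T\circ\theta=\theta\circ E_0$. It takes the doubled
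discontinuities of $E_0$ and $E_0^{-1}$ to the endpoints of the arcs of $\widetilde T$.

The components of $\TT\setminus\theta(K_0)$ correspond to the points where $S_0$ meets
the vertical separatrices. An incoming separatrix gives a sequence of distinct
components $\dots,U_{-2},U_{-1},U_0$, each mapped onto the next, where $U_0$ is a
component of the complement of the domain of $\widetilde T$. An outgoing separatrix gives
such a sequence $U_0,U_1,\dots$, where $U_0$ is a component of the complement of the
range. Each component belongs to exactly one sequence. In particular there is no
periodic point.

All this applies to $T$ as well. Match the two Cantor sets through $K_0$, match the arcs
$U_0$ affinely, and extend along the sequences by the dynamics. The result is a
bijection of $\TT$ preserving the cyclic order, hence a homeomorphism, and it is the
required conjugacy. \qed

\medskip
\no{\bf Proof of Theorem \ref{circle}:}
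If $g$ is $C^2$-close to the identity, then $g\circ T$ is an $\varepsilon$-perturbation of $T$,
with $P_c=\id$ and $Q_c$ a normalized restriction of $g$. Apply Proposition \ref{stable}. \qed

\medskip
\no{\bf Proof of Theorem \ref{main}:}
We construct $X$, examine the return maps of its perturbations, and then construct the
equivalences.

\smallskip
\no\emph{A smooth field on the cut surface.}
Cut $M_0$ along $S_0$. The resulting surface has an entrance circle $S^-$ and an exit
circle $S^+$. It is a union of rectangles glued along stars, each star consisting of a
singular point and its separatrix segments. Thicken every star to a disc with arms.
This does not change the topological type.

At each corner put a linear saddle $x\partial_x-y\partial_y$, whose positive quadrant lies in
the adjacent rectangle. The side of that rectangle is thus formed by one stable and one
unstable separatrix. Let $\Gamma$ be the set of these saddles. Let the flow cross each
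rectangle from $S^-$ to $S^+$.

In each incoming arm put a sink. Let it attract the trajectories entering through that
arm, and the remaining unstable separatrices of the two adjacent saddles. Symmetrically,
put a source in each outgoing arm. In each thickened star, the remaining separatrices of
the saddles bound a central disc. Add cross-caps to one central disc, as many as are needed
to reach the genus of $M$. Fill the central regions with gradient-like flows without
saddle connections.

We have a surface $W$ with a $C^\infty$ gradient-like field $X_0$, which has hyperbolic
singularities and no saddle connection. By Smale [Sma, Theorem B], such a field has a
Morse function $f$ which is constant on $S^-$ and on $S^+$, where it takes its extreme
values, and satisfies $X_0f>0$ off the singularities. Up to constants, $f$ may be
prescribed near the singularities. We take $f=(x^2-y^2)/2+\mathrm{const}$ near $\Gamma$, and so that
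$X_0f$ is comparable to the squared distance to the singular set.

\smallskip
\no\emph{Inserting the maps $C_c$.}
In the positive quadrant of the saddle $c$ use the coordinates $t=\log(x/y)$ and
$\ell=\log I$, where $I=xy$. Write $\log C_c(e^\ell)=\ell+\kappa(\ell)$. The function $\kappa$
is smooth and periodic, and $\kappa'>-1$. Let $\beta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on
$(-\infty,-1]$ and to $1$ on $[0,\infty)$. For large numbers $\tau$ and $-\ell_0$ put
\begin{equation}\label{Phi}
\Phi(t,\ell)=\Big(t,\ \ell+\beta(t/\tau)\,\beta\big((\ell_0-\ell)/\tau-1\big)\,\kappa(\ell)\Big).
\end{equation}
This is a diffeomorphism when $\tau$ is large. Replace $X_0$ in the quadrant by
$$X=(1+\omega)\,x\partial_x-y\partial_y ,$$
where $\omega$ is such that the trajectories are the images under $\Phi$ of the lines
$\ell=\mathrm{const}$. That is, $\omega/(2+\omega)$ is the slope $d\ell/dt$ of these curves.

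The function $\omega$ is supported in the cone $e^{-\tau}\le x/y\le1$, and near the origin
if $-\ell_0$ is large. Its derivatives of each order in $(t,\ell)$ are bounded, and those of
orders $0$ and $1$ are $O(1/\tau)$. Since $x\le y$ on the support, $\omega x$ has Lipschitz
constant $O(1/\tau)$. This gives (a1). Also $Xf=(1+\omega)x^2+y^2$, so $f$ keeps its properties.
Near the origin $X$ is invariant under the homothety of ratio $\sqrt\delta$, and a
trajectory entering the cone with a small value $I$ leaves it with the value $C_c(I)$.

Parametrize $S^-$ by $\TT$ so that the arcs $D_b$ are the bottoms of the rectangles, and
so that near $0$ the coordinate of $I_c^-$ is the function $I$, transported by the flow.
Parametrize the tops of the rectangles by the arcs $R_b$ so that the holonomy is $T$.
Near the endpoints this parameter is again $I$. So it extends to a smooth
parametrization of $S^+$ by $\TT$. Glue $S^+$ to $S^-$ by these parametrizations, using flow collars.
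The gluing is isotopic to the original one, so the surface obtained is $M$.

We now have $X\in\XX^\infty_\Gamma(M)$, with return map $T$. Every closed trajectory must
cross the gluing circle. The separatrices that cross it are those of the endpoints of the $D_b$
and the $R_b$, and they stay in the Cantor set without joining two saddles, as in $M_0$.
So (a2) follows from Proposition \ref{stable}.

\smallskip
\no\emph{The return map of a perturbation.}
Let $\|Y-X\|_{\Gamma,2}<\varepsilon$. After a small smooth change of coordinates, supported near
the singularities outside $\Gamma$, we may assume that $Y$ vanishes at every singularity
of $X$. Then $Yf>0$ elsewhere in $W$.

Fix a saddle in $\Gamma$ and put $u_0=e^{-\tau}$. In the sector $|x|\le u_0y$ use the
coordinates $u=x/y$ and $s=-\log y\ge s_0$. Because our norm is scale invariant, the
trajectories of $Y$ satisfy
$$
du/ds=\Theta(u,s),\qquad \|\Theta-2u\|_{C^2}=O(\varepsilon).
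$$
This equation is uniformly expanding. So exactly one solution $u_*(s)$ stays in the
sector, and $u_*=O(\varepsilon)$. It is a stable separatrix of $Y$. The other three
separatrices are obtained in the same way, and the sectors in between are crossed in
bounded time.

Consider the solution which reaches $u=u_0$ at $s=s_1$, and let $U(s_1)$ be its value at
$s_0$. The variational equation gives
$$
U'(s_1)=-\Theta(u_0,s_1)\exp\Big(-\int_{s_0}^{s_1}\partial_u\Theta\,ds\Big),
\qquad \frac{\partial u(s)}{\partial s_1}=O(e^{s-s_1}).
$$
Differentiating the logarithm of the first expression, we get $U''/U'=-2+O(\varepsilon)$,
uniformly in $s_1$. The solution enters the cone with $I=u_0e^{-2s_1}$. Hence the map
$I\mapsto U-u_*(s_0)$ is $O(\varepsilon)$-straight. The same holds on the outgoing side of the cone.

The passage through the cone takes bounded time. By the invariance of $X$ under the
homothety, its holonomy is $C_c\circ P'$, where
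$I^{j-1}D^j(P'-\id)(I)=O(\varepsilon)$ for $j=0,1,2$. So $P'$ is $O(\varepsilon)$-straight. The
remaining parts of the holonomy from $S^-$ to $S^+$ follow compact regular arcs of
trajectories, and change by $O(\varepsilon)$ in the $C^2$ topology.

Therefore, near each new endpoint, the return map $T_Y$ has the form
$Q_c\circ C_c\circ P_c$, with $P_c$ and $Q_c$ both $O(\varepsilon)$-straight and
$C^2$-close to the identity away from $0$. Extend $P_c$ to $[0,1]$, keeping it $C^2$-close to the
identity there and fixing $1$, and define $Q_c$ by the same equation. After rescaling the
target we obtain (e2), and (e1) is clear. So, for $\varepsilon$ small, Proposition \ref{stable} gives a
conjugacy $h$ from $T$ to $T_Y$.

\smallskip
\no\emph{The equivalence.}
In $W$, the separatrices of $Y$ are close to those of $X$. They end at the same sinks,
sources or boundary circles, and meet the levels of $f$ in the same order. Thus they
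divide $W$ into corresponding open strips. The trajectories of a strip are parametrized
by an open interval, and they converge, at its two ends, to the two broken trajectories
which bound the strip.

For each pair of corresponding strips choose a homeomorphism between these intervals,
respecting the two ends. If the strips meet $S^-$ or $S^+$, use $h$. This is consistent
when they meet both, because $h\circ T=T_Y\circ h$. Send each point of $W$ to the point of the
corresponding trajectory, separatrix or singularity of $Y$ at which $f$ has the same value.
This is a bijection. It is continuous, by continuous dependence inside the strips and by
the convergence to broken trajectories at their sides. It equals $h$ on both $S^-$ and
$S^+$, so it descends to a homeomorphism of $M$. This homeomorphism takes the oriented
trajectories of $X$ to those of $Y$, which proves (a3). \qed

\medskip
\no{\bf Proof of Theorem \ref{variants}:}
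The ball in (a3) contains a Whitney $C^2$ neighborhood of $X$ on $M\setminus\Gamma$, and
the equivalences constructed above fix $\Gamma$. So $X$ is stable off $\Gamma$. This property is
preserved by $C^\infty$ diffeomorphisms of $M\setminus\Gamma$, and by multiplication by
positive $C^\infty$ functions on $M\setminus\Gamma$.

For the first field, multiply $X$ by a $C^\infty$ function which is positive off $\Gamma$ and
flat on $\Gamma$. The derivatives of $X$ grow at most polynomially near $\Gamma$, so the
product is $C^\infty$ on $M$.

For the second, replace $\beta(t/\tau)$ in (\ref{Phi}) by $\beta(t/\tau(\ell))$, where
$$\tau(\ell)=\tau+\tfrac1{10}\log\big(1+(\ell-\ell_0)^2\big).$$
For large $\tau$ we get another diffeomorphism $\Phi_1$, and a field $X_1$ which equals
$(1+\omega_1)x\partial_x-y\partial_y$ in the quadrants and $X$ elsewhere. The function $\omega_1$ and its
first derivatives in $(t,\ell)$ are $O(1/\tau(\ell))$, so they tend to $0$ at the saddle. Since
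$x\le y$ on its support, $\omega_1x$ is $C^1$ with zero derivative at the origin. Thus $X_1$
is $C^1$ and all its singularities are hyperbolic.

The support of $\omega_1$, and the set where $\Phi_1\circ\Phi^{-1}$ differs from the identity,
accumulate on the coordinate axes only at the origin. So $X_1$ is $C^\infty$ off $\Gamma$, and
the maps $\Phi_1\circ\Phi^{-1}$ extend by the identity to a $C^\infty$ diffeomorphism of
$M\setminus\Gamma$, which is a homeomorphism of $M$. It takes $X$ to a positive multiple of $X_1$.
Hence $X_1$ satisfies (a2) and is stable off $\Gamma$. \qed

\end{document}
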